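# The Speed of Equidistribution of Periodic Points of Polynomial Diffeomorphisms of $\mathbf C^2$

Claude

*Autonomous unpublished manuscript*

## §1. Introduction.

Let $f$ be a polynomial automorphism of $\mathbf C^2$ with dynamical degree $d\ge2$. The points with bounded orbit form a compact set $K$. This set carries the equilibrium measure $\mu$, which is the unique measure of maximal entropy [BLS1]. Bedford, Lyubich and Smillie [BLS2] proved that the periodic points of $f$ are equidistributed with respect to $\mu$. Here we determine the speed of this convergence, up to a power of the period.

As in [BLS2], write ${\rm Fix}_n$ for the set of solutions of $f^n(z)=z$ and ${\rm Per}_n$ for those of least period $n$. Write ${\rm SPer}_n$ for the saddles of least period $n$, that is, the points of ${\rm Per}_n$ at which $Df^n$ has eigenvalues $|\lambda^s|<1<|\lambda^u|$. Thus
$${\rm SPer}_n\subset{\rm Per}_n\subset{\rm Fix}_n.\tag{1}$$
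Counted with multiplicity, ${\rm Fix}_n$ has $d^n$ points [FM].

Fix a bounded open neighborhood $\Omega$ of $K$. For $0<\theta\le1$, let $\mathcal P_\theta$ be the class of plurisubharmonic (psh) functions on $\Omega$ with $|\phi|\le1$ and $|\phi(z)-\phi(z')|\le\|z-z'\|^\theta$. The discrepancy of a set $P_n\subset{\rm Fix}_n$ is
$$\mathcal D_\theta(P_n)=\sup_{\phi\in\mathcal P_\theta}\Big|\frac1{d^n}\sum_{p\in P_n}\phi(p)-\int\phi\,d\mu\Big|.$$

**Theorem 1.** *Let $P_n$ be any of the three sets in (1). For every $\theta\in(0,1]$ there is a constant $C$ such that*
$$\mathcal D_\theta(P_n)\le n^C\,d^{-n/2}\qquad\text{for all }n\ge2.\tag{2}$$
*If $\theta$ is small enough, depending on $f$ and $\Omega$, there is also $c>0$ such that*
$$\mathcal D_\theta(P_n)\ge c\,n\,d^{-n/2}\qquad\text{for all large }n.\tag{3}$$

No assumption is made on hyperbolicity, on the Jacobian, or on the field of definition. Both bounds remain true if the points are counted with multiplicity. On a ball, a $C^2$ function is a difference of Lipschitz psh functions, so (2) gives
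$$\Big|\frac1{d^n}\sum_{p\in P_n}\phi(p)-\int\phi\,d\mu\Big|\le n^C d^{-n/2}\,\|\phi\|_{C^2}.\tag{4}$$
Interpolation then gives the rate $n^Cd^{-\alpha n/4}$ for functions of class $C^\alpha$, $0<\alpha\le2$.

The proof in [BLS2] rests on Pesin theory and gives no rate. The qualitative theorem has been extended to birational maps of surfaces [Du], to Hénon-type maps of $\mathbf C^k$ [DS], and to automorphisms of compact Kähler manifolds [LZ]. The closest earlier result is due to de Thélin, Dinh and Kaufmann [DDK2], who recently proved that the convergence in [BLS2] is exponentially fast. They use a quantitative Pesin theory at a scale $d^{-\alpha n}$ with $\alpha$ small, with losses that involve the Hölder exponents of the Green functions. Theorem 1 gives the optimal exponent and shows that it is the same for all $f$. For rational maps of the sphere, the rate $(nd^{-n})^{1/2}$ on Lipschitz functions was obtained by arithmetic methods in [FRL] and [GV]. For endomorphisms of $\mathbf P^k$, a non-explicit exponential rate is proved in [DDK1].

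The main step is a bound on the number of periodic points that are not saddles.

**Theorem 2.** *There is a constant $C$ with the following property. For all $n\ge2$ and $T\ge1$, at least $d^n-n^CT^4d^{n/2}$ points of ${\rm Fix}_n$ are saddles at which the eigenvalues of $Df^n$ satisfy $|\lambda^s|<1/T$ and $|\lambda^u|>T$.*

In particular, the sinks, sources and non-hyperbolic points fixed by $f^n$ have total multiplicity at most $n^Cd^{n/2}$.

**Corollary 1.** *We have $\#{\rm SPer}_n=d^n+O(n^Cd^{n/2})$. For even $n$,*
$$\#{\rm SPer}_n\le\#{\rm Per}_n\le d^n-(1-o(1))\,d^{n/2}.$$

Taking $\phi=1$, we see that the exponent $1/2$ in (4) is also optimal for ${\rm SPer}_n$ and ${\rm Per}_n$.

**Corollary 2.** *Let $\zeta_f(t)=\prod(1-t^{\#\mathcal O})^{-1}$, the product being over all saddle orbits $\mathcal O$. Then $(1-dt)\zeta_f(t)$ extends holomorphically and without zeros to the disk $|t|<d^{-1/2}$.*

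For smooth diffeomorphisms of real surfaces, Liao and Tong [LT] obtain analogues of these corollaries with an unspecified exponential gain.

Two points are left open. We do not determine the exact power of $n$ between (2) and (3). We also do not know whether (4) is sharp when $P_n={\rm Fix}_n$.

The proof uses no Pesin theory. We study the equation $f^n(z)=z+v$ for a random, exponentially small $v$. On average, its solutions are described by a Monge–Ampère measure whose potential is known up to a small error. A solution at which $Df^n$ has large trace lies next to a saddle, so the problem is to count the remaining solutions. Along the orbit of such a solution, two times at most about $n/2$ apart control the derivative over a whole period (Lemma 2). The segment between these times contributes at most $d^{n/2}$ to the count, and the Counting Lemma shows that the rest of the period contributes only a power of $n$.

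Several ideas come from earlier work. Viewing an orbit from its midpoint is the device behind Dinh's mixing rate $d^{-n/2}$ [D]. Perturbing the diagonal is in the spirit of [DS]. The principle that a stretch of orbit with controlled derivative creates no entropy goes back to Yomdin [Y] and underlies the neutral blocks of [BCS] and [LT]. Here it is implemented by inequalities of Chern–Levine–Nirenberg type. The peaks in Lemma 2 are finite-time relatives of the critical points of [PR].

## §2. Green functions, controlling pairs and the Counting Lemma.

**Green functions.** Our statements are unaffected by polynomial conjugacy and by replacing $f$ with $f^{-1}$. By [FM] we may therefore assume that $f$ is a composition of generalized Hénon maps whose constant Jacobian satisfies $|\det Df|\le1$. Then $\deg f^{\pm k}=d^k$. We write $z_k=f^k(z)$, and we normalize $dd^c$ so that $dd^c\log|t|=\delta_0$ in $\mathbf C$.

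We use the following standard facts; see [BS1], [BS3], [FS], [Si].

(G1) The functions $G^\pm=\lim d^{-k}\log^+\|f^{\pm k}\|$ are psh, Hölder continuous on bounded sets, and pluriharmonic where positive. They satisfy $G^\pm\circ f^{\pm1}=d\,G^\pm$.

(G2) There are distinct points $I^\pm$ on the line at infinity of $\mathbf P^2$ such that $G^\pm-\log^+\|z\|$ is bounded above on $\mathbf C^2$ and bounded outside any neighborhood of $I^\pm$. Hence $G:=\max(G^+,G^-)=\log^+\|z\|+O(1)$, and $K=\{G=0\}$.

(G3) The measure $\mu=dd^cG^+\wedge dd^cG^-$ is an invariant, mixing probability measure on $K$, and it is not a point mass.

From pluripotential theory [Kl] we need the Chern–Levine–Nirenberg inequality and one mass bound: a locally bounded psh function $u\le c\log^+\|z\|+O(1)$ on $\mathbf C^2$ satisfies $\int(dd^cu)^2\le c^2$.

Fix $n\ge8$ and put
$$F=f^n-{\rm id},\qquad M=\max(d^nG^+,G^-).$$
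By (G1),
$$G(z_k)\le d^{-\min(k,n-k)}M(z)\qquad(0\le k\le n).\tag{5}$$
The letter $C$ denotes constants independent of $n$ and of the parameter $T$.

**Lemma 1.** *We have $\big|\log^+\|F\|-M\big|\le C$ on $\mathbf C^2$, and $(dd^cM)^2=d^n\mu$.*

*Proof.* Since $M=\max(G(z),G(z_n))$, (G2) gives $\log^+\max(\|z\|,\|z_n\|)=M+O(1)$. For the first claim it therefore suffices to show that $\|z_n-z\|\ge c\max(\|z\|,\|z_n\|)$ when $M$ is large, with $c>0$ independent of $n$.

Suppose not. Then along a sequence of pairs $(n,z)$ we have $M\to\infty$, both $\log\|z\|$ and $\log\|z_n\|$ equal $M+O(1)$, and $z$ and $z_n$ tend to the same point at infinity. Since $G^+(z)\le M/2$, this point is $I^+$. Since $G^-(z_n)\le M/2$, it is $I^-$. This is a contradiction.

For the second claim put $u^+=d^nG^+$ and $u^-=G^-$. The current $dd^cM$ is supported in $\{u^+=u^-\}$, where $M=u^+$. The current $dd^cu^+$ is supported in $\{u^+=0\}$, where $M=u^-$. Hence
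$$(dd^cM)^2=dd^c(u^+dd^cM)=dd^c(M\,dd^cu^+)=dd^c(u^-dd^cu^+)=d^n\mu.\qquad\square$$

In particular $F$ is proper. Every fiber of $F$ therefore has $d^n$ points with multiplicity, and almost every fiber has $d^n$ distinct points.

**Almost periodic points.** Let $\mathbf B(R)$ be the closed ball of radius $R$ about the origin. By Lemma 1 and (5) there is $R$, independent of $n$, such that
$$\|F(z)\|\le1\ \Longrightarrow\ z_0,\dots,z_n\in\mathbf B(R).\tag{6}$$
Choose $\kappa\ge\max(1,\log d)$ so that the first and second derivatives of $f^{\pm1}$ are bounded by $e^\kappa$ on $\mathbf B(R+2)$.

Suppose that $z_0,\dots,z_l\in\mathbf B(R+1)$ and $\|z'-z\|\le e^{-\kappa l}$. Induction and the chain rule show that $z'_0,\dots,z'_l\in\mathbf B(R+2)$ and
$$\|z'_l-z_l\|\le e^{\kappa l}\|z'-z\|,\qquad\|Df^l(z')-Df^l(z)\|\le e^{3\kappa l}\|z'-z\|.\tag{7}$$
The same holds for $f^{-1}$.

Fix a constant $A\ge8$, on which $C$ may depend, and put
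$$N=e^{\kappa n},\qquad\rho=N^{-A},\qquad X=\{\|F\|\le3\rho\}.$$
By (6) and (7), every $z\in X$ satisfies
$$\|z_{l+n}-z_l\|\le3N\rho\quad(0\le l\le n),\qquad z_0,\dots,z_{2n}\in\mathbf B(R+1).\tag{8}$$

Fix a smooth convex function $\sigma$ on $\mathbf R$ with $\sigma=0$ on $(-\infty,0]$ and $\sigma'=1$ on $[1,\infty)$. Then $t-1\le\sigma(t)\le\max(t,0)$. The measure $\nu=\big(dd^c\sigma(\log(\|v\|/\rho))\big)^2$ is a smooth probability measure supported in $\{\|v\|\le3\rho\}$. The function
$$H=\sigma\big(\log(\|F\|/\rho)\big)$$
is smooth and psh, and by Lemma 1
$$(dd^cH)^2=F^*\nu,\qquad|H-M|\le Cn.\tag{9}$$
For $T\ge1$ set
$$X_T=\{z\in X:|{\rm tr}\,Df^n(z)|<T+3\}.$$
Our aim in this section is to bound the mass of $F^*\nu$ on $X_T$.

**Controlling pairs.** We begin with a statement in linear algebra. All intervals of times are intervals of integers.

**Lemma 2.** *Let $\gamma>0$ and $n\ge8$. Let $|\cdot|_k$, $k\in\mathbf Z$, be Hermitian norms on $\mathbf C^2$ such that $|\xi|_k\to0$ as $k\to+\infty$ for every $\xi$. Then there are an interval $J=[a,a+n]$, a nonempty set $Z\subset J$ of at most four points, and times $i\le j$ in $J$ with $j-i\le n/2+1$, such that*
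$$e^{\gamma r_k}|\xi|_k\le8e^{12\gamma}\,e^{10\gamma(n/2-(j-i))}\,\big(|\xi|_i+|\xi|_j\big)\tag{10}$$
*for all $k\in J$ and all $\xi$, where $r_k={\rm dist}(k,Z)$.*

*Proof.* We use the following observation. Let $[\,\cdot\,]_k$, $k\in J$, be Hermitian norms, and put $[\xi]=\max_{k\in J}[\xi]_k$. Suppose that $\eta$ and $\zeta$ are nonzero and orthogonal for $[\,\cdot\,]_t$, and that $[\eta]\le Q[\eta]_t$ and $[\zeta]\le Q'[\zeta]_l$. Then
$$[\xi]\le2QQ'\big([\xi]_t+[\xi]_l\big)\quad\text{for all }\xi.\tag{11}$$
Indeed, write $\xi=\eta'+\zeta'$ with $\eta'\in\mathbf C\eta$ and $\zeta'\in\mathbf C\zeta$. Then $[\eta']\le Q[\xi]_t$ and $[\zeta']\le Q'([\xi]_l+[\eta'])$, while $Q,Q'\ge1$.

Call $(\eta,t)$ a *peak of depth $b$* if $\eta\neq0$ and $|\eta|_k\le|\eta|_t$ for all $k\ge t-b$.

*Case 1: there is no peak of depth $3n/4$.* We choose $a$, $\eta$ and $t$ as follows.

- If there is a peak $(\eta,t)$ of depth $3n/8$, put $a=\lceil t-3n/8\rceil$.
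- If there is none, put $a=0$, take any $\eta\ne0$, and let $t$ maximize $|\eta|_k$ over $k\ge0$.

Let $\zeta\neq0$ be orthogonal to $\eta$ for $|\cdot|_t$, and let $l$ maximize $|\zeta|_k$ over $k\ge a$. Then $(\zeta,l)$ is a peak of depth $l-a$. In the first situation $3n/8-1<t-a\le3n/8$ and $0\le l-a<3n/4$. In the second, $0\le t,l<3n/8$. In both, $t,l\in J$ and $|t-l|\le3n/8+1$.

Take $\{i,j\}=\{t,l\}$ and $Z=\{a,a+n\}$. By (11) with $Q=Q'=1$, we have $|\xi|_k\le2(|\xi|_i+|\xi|_j)$ for $k\in J$. Since $r_k\le n/2\le10(n/2-(j-i))+10$, this gives (10).

*Case 2: there is a peak of depth $3n/4$.* After translating time and scaling, we have a vector $\eta$ with $|\eta|_k\le|\eta|_0=1$ for $|k|\le3n/4$. We use nothing else, so we may reverse time if we wish.

For $|k|\le n/2$ put $\tau_k=\min(|k|,n/2-|k|)$. Let $t$ maximize $e^{\gamma\tau_k}|\eta|_k$ over this range. We may assume $t\ge0$. Put $s=\tau_t$, so that $s\le n/4$ and $s\le t\le n/2-s$. Maximality gives
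$$|\eta|_t\ge e^{-\gamma s},\qquad e^{\gamma\tau_k}|\eta|_k\le e^{\gamma s}\quad(|k|\le n/2).$$

Let $a=\lceil(s-n)/2\rceil$ and $Z=\{a,0,t,a+n\}$. Then $J\subset[-n/2,3n/4]$. Each of the three intervals $[a,0]$, $[0,t]$, $[t,a+n]$ has length at most $n/2-s/2+1$. For $k\in J$ we have $r_k\le\tau_k+s/2+1$ if $k\le n/2$, and $r_k\le s/2+1$ if $k>n/2$. So for the norms $[\xi]_k=e^{\gamma r_k}|\xi|_k$ we have $[\eta]\le e^{\gamma(3s/2+1)}$, and hence
$$[\eta]\le Q\min([\eta]_0,[\eta]_t),\qquad Q=e^{\gamma(5s/2+1)}.$$

Let $\zeta\ne0$ be orthogonal to $\eta$ at time $0$, and choose $l\in J$ with $[\zeta]=[\zeta]_l$. By (11),
$$[\xi]\le2Q([\xi]_0+[\xi]_l).$$
If $l\le t$, take $\{i,j\}=\{0,l\}$. If $l>t$, apply the last inequality to a vector $\zeta'\neq0$ orthogonal to $\eta$ at time $t$. This gives $[\zeta']\le4Q[\zeta']_{l'}$ for some $l'\in\{0,l\}$. We then take $\{i,j\}=\{t,l'\}$ and apply (11) again. In either case
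$$[\xi]\le8Q^2([\xi]_i+[\xi]_j)\le8e^{\gamma(5s+2+r_i+r_j)}(|\xi|_i+|\xi|_j).$$
Moreover $i$ and $j$ lie in the same one of the three intervals. Therefore
$$s/2+r_i+r_j\le n/2+1-(j-i),$$
and (10) follows. $\square$

From now on $\gamma=\frac1{40}\log d$. A *type* is a choice of $(a,Z,i,j)$ as in Lemma 2, with $0\le a<n$. There are at most $n(n+1)^6$ types.

Let $\omega_k=dd^c\|z_k\|^2$. Up to a fixed factor, this is the Hermitian form $\xi\mapsto\|Df^k(z)\xi\|^2$. Given a type, put
$$\Theta=\omega_i+\omega_j,\qquad g_k=\frac{2\,\omega_k\wedge\Theta}{\Theta^2}.$$
Thus $g_k$ is the trace of $\omega_k$ with respect to $\Theta$. In particular $\omega_k\le g_k\Theta$ and $g_i,g_j\le2$. With a large constant $C_1\ge d$, define
$$E=C_1T^2d^{(n/2-(j-i))/2}\ge1,\qquad B=\{z\in X:\ g_k(z)\le Ee^{-2\gamma r_k}\text{ for all }k\in J\}.$$

**Lemma 3.** *If $C_1$ is large enough, depending only on $d$, the sets $B$ attached to the different types cover $X_T$.*

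*Proof.* Let $z\in X_T$ and $\Gamma=Df^n(z)$. Since $|\det\Gamma|\le1$, both eigenvalues of $\Gamma$ have modulus less than $T+4\le5T$. For $k=qn+l$ with $0\le l<n$, put
$$|\xi|_k=(5T)^{-k/n}\,\|Df^l(z)\,\Gamma^q\xi\|.$$
These norms satisfy the hypothesis of Lemma 2. Since $|\xi|_{k+n}=|\Gamma\xi|_k/(5T)$, inequality (10) persists when all times are shifted by a multiple of $n$. So we may take $0\le a<n$.

For $0\le l<n$, (7) gives $\|Df^l(z_n)-Df^l(z)\|\le3N^3\rho\le1/(2N)$, whereas $\|Df^l(z)^{-1}\|\le N$. Hence $(5T)^{k/n}|\xi|_k$ and $\|Df^k(z)\xi\|$ agree within a factor $2$ for $0\le k<2n$. On $J$ the factor $(5T)^{k/n}$ varies by a ratio of at most $5T$. Squaring (10), we obtain at the point $z$
$$\omega_k\le CT^2e^{20\gamma(n/2-(j-i))}e^{-2\gamma r_k}\,\Theta\qquad(k\in J),$$
where $C$ depends only on $\gamma$. It remains to take traces and to note that $e^{20\gamma}=d^{1/2}$. $\square$

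**Propagation of mass.** The next lemma is a form of the Chern–Levine–Nirenberg inequality.

**Lemma 4.** *Let $\alpha$ be a smooth closed positive $(1,1)$-form on $\mathbf C^2$. Let $u\ge0$ be a smooth function such that $U=\{u<1\}$ is bounded and $dd^cu\le\alpha$ on $U$. Let $w$ be a smooth function with $0\le w\le b$ on $U$, and suppose that $\alpha'=\alpha+dd^cw\ge0$. Then*
$$\int_{\{u<1/2\}}\alpha'^2\le16(1+4b)^2\int_U\alpha^2.$$

*Proof.* Put $\chi=\max(1-u,0)$. For $q\ge3$ the function $\chi^q$ is $C^2$ with compact support, and $dd^c\chi^q\ge-q\chi^{q-1}\alpha$. For any smooth closed positive $(1,1)$-form $S$, Stokes' theorem gives
$$\int\chi^q\,dd^cw\wedge S=\int(w-b)\,dd^c\chi^q\wedge S\le qb\int\chi^{q-1}\alpha\wedge S.$$
Hence $\int\chi^q\alpha'\wedge S\le(1+qb)\int\chi^{q-1}\alpha\wedge S$. Apply this with $q=4$, $S=\alpha'$, and then with $q=3$, $S=\alpha$. $\square$

**The Counting Lemma.** *For all $n\ge8$ and $T\ge1$,*
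$$\int_{X_T}(dd^cH)^2\le n^CT^4d^{n/2}.$$

*Proof.* By Lemma 3 and the bound on the number of types, it suffices to fix a type and to estimate the integral over $B$.

*Step 1: the initial form.* Let $dV$ be the Euclidean volume form. Write $\Theta^2=e^\psi dV$ and $2\omega_k\wedge\Theta=e^{\psi_k}dV$. Up to a constant factor, $e^\psi$ is the sum of the squared moduli of the $2\times2$ Jacobian minors of $z\mapsto(z_i,z_j)$. Likewise $e^{\psi_k}$ is a sum of squared moduli of polynomials. Neither function vanishes. So $\psi$ and $\psi_k$ are smooth and psh, and $\log g_k=\psi_k-\psi$. Put
$$\beta=dd^c\Big(\psi+E\log\big(1+\|z_i\|^2+\|z_j\|^2\big)\Big).$$
Then $\beta\ge dd^c\psi\geq 0$. On the bounded set $W=\{z:z_i,z_j\in\mathbf B(R+2)\}$ we also have $E\,\Theta\le C\beta$.

To estimate the mass of $\beta^2$, use $z_l$ as the coordinate, where $l=\lfloor(i+j)/2\rfloor$. In this coordinate $z_i$ and $z_j$ have degree at most $\Delta=d^{(j-i+1)/2}$. Since $\det Df$ is constant, the minors have degree at most $2\Delta$. The potential of $\beta$ is therefore at most $6E\Delta\log^+\|z_l\|+O(1)$, and
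$$\int\beta^2\le36E^2d^{\,j-i+1}\le CT^4d^{n/2}.\tag{12}$$

*Step 2: two operations.* Call a pair $(u,\alpha)$ *admissible* if the following hold:

- $u\ge0$ is smooth and vanishes on $B$, and its *region* $U=\{u<1\}$ is contained in $W$;
- $\alpha$ is a smooth closed $(1,1)$-form with $\alpha\ge\beta$ on $\mathbf C^2$ and $dd^cu\le\alpha$ on $U$.

The *mass* of the pair is $\int_U\alpha^2$.

To get a first pair, take a smooth function $\chi\geq0$ equal to $0$ on $\mathbf B(R+1)$ and to $1$ outside $\mathbf B(R+2)$. By (8), the pair $(\chi(z_i)+\chi(z_j),\,C\beta)$ is admissible for large $C$. By (12), its mass is at most $CT^4d^{n/2}$.

Let $(u,\alpha)$ be admissible, and let $w\ge0$ be a smooth function that vanishes on $B$. We can incorporate $w$ in two ways.

(I) Suppose that $dd^cw\ge-\beta$ everywhere and $w\le C$ on $U$. Then $(2u+w,\,3\alpha+dd^cw)$ is admissible. Its region lies in $\{u<1/2\}\cap\{w<1\}$. By Lemma 4, applied to $3\alpha$, the mass increases by at most a constant factor.

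(II) Suppose that $dd^cw\le C\beta$ on $U$. Then $(u+w,\,(1+C)\alpha)$ is admissible. Its region lies in $U\cap\{w<1\}$. Again the mass increases by at most a constant factor.

*Step 3: advancing along the orbit.* Put $C_2=e^{2\kappa+2}$. Say that a time $k\in J$ is *controlled* by an admissible pair if $z_k\in\mathbf B(R+2)$ and $g_k\le C_2E$ throughout its region. The times $i$ and $j$ are always controlled. A controlled time stays controlled under (I) and (II), because the region only shrinks. Put
$$L_k=1+\lfloor\gamma r_k/(2\kappa)\rfloor.$$
We claim that if $k$ is controlled, then after one operation of each kind, every $l\in J$ with $|l-k|\le L_k$ is controlled.

First consider
$$w=\frac1{1+\gamma r_k}\,\sigma\big(\log(g_k/E)+2\gamma r_k\big).$$
This function vanishes on $B$. Since $\sigma$ is convex and $0\le\sigma'\le1$, we have $dd^cw\ge-dd^c\psi\ge-\beta$. Since $k$ is controlled, $w\le2+\log C_2$ on $U$. So (I) applies. On the new region $w<1$, and therefore $g_k\le e^2Ee^{-\gamma r_k}$. With $\delta=e^{-\kappa L_k}$ we have $\delta^{-2}\le e^{2\kappa+\gamma r_k}$, so on this region
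$$\delta^{-2}g_k\le C_2E.\tag{13}$$

Next choose a smooth function $\chi\ge0$ that vanishes on $f^k(X)$, equals $1$ outside the $\delta$-neighborhood of $f^k(X)$, and has second derivatives at most $C\delta^{-2}$. Such a function is obtained by mollifying an indicator function. By (13), on the current region,
$$dd^c\big(\chi(z_k)\big)\le C\delta^{-2}\omega_k\le CE\,\Theta\le C\beta.$$
So (II) applies to $\chi(z_k)$.

If $z$ lies in the resulting region, then $\|z_k-y_k\|\le\delta$ for some $y\in X$. By (7) and (8), $z_l\in\mathbf B(R+2)$ for all $l\in J$ with $|l-k|\le L_k$. For these $l$ the chain rule gives $\omega_l\le\delta^{-2}\omega_k$, so $g_l\le C_2E$ by (13). This proves the claim. Note that the constants do not depend on $k$ or on the earlier operations.

Starting from $j$, we move to the right by the jumps $k\mapsto\min(k+L_k,a+n)$ until we reach $a+n$. Starting from $i$, we move to the left in the same way until we reach $a$.

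This takes $O(\log n)$ jumps. Indeed, the times with $2^q\le r_k<2^{q+1}$ lie in at most eight intervals of length $2^q$, and at such times $L_k\ge2^q\gamma/(2\kappa)$. So each of these intervals is visited at most $1+2\kappa/\gamma$ times in each direction. Only $O(\log n)$ values of $q$ occur, and at most four times have $r_k=0$.

We thus obtain an admissible pair that controls $a$ and $a+n$. Its mass is at most $C^{\log n}T^4d^{n/2}$, hence at most $n^CT^4d^{n/2}$ after enlarging $C$.

*Step 4: closing the orbit.* Consider the psh function
$$w=\frac1n\,\sigma\Big(\log\frac{\|z_{a+n}-z_a\|}{3N\rho}\Big).$$
It vanishes on $X$ by (8). It is at most $C$ on the current region, because $a$ and $a+n$ are controlled and $\log(1/\rho)=A\kappa n$. Apply (I), and call the resulting pair $(u,\alpha)$.

On its region $U$ we have $\|z_{a+n}-z_a\|\le3e^{n+1}N\rho\le1/N$. By (6), applied to $z_a$, the points $z_a,\dots,z_{a+n}$ lie in $\mathbf B(R)$. Going back $a<n$ steps with (7), we get $\|z_n-z_0\|\le1$. Hence $0\le H\le Cn$ on $U$. Since $u=0$ on $B$, Lemma 4 gives
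$$\int_B(dd^cH)^2\le\int_{\{u<1/2\}}(\alpha+dd^cH)^2\le Cn^2\int_U\alpha^2\le n^CT^4d^{n/2},$$
where $C$ has been enlarged once more. $\square$

## §3. Proofs of the theorems.

For $\|v\|\le3\rho$, put
$$Y(v)=F^{-1}(v)\setminus X_T,\qquad b(v)=d^n-\#Y(v).$$
For almost every $v$, the number $b(v)$ counts the points of $F^{-1}(v)\cap X_T$. By (9), the change of variables formula and the Counting Lemma,
$$\int b(v)\,d\nu(v)=\int_{X_T}F^*\nu\le n^CT^4d^{n/2}.\tag{14}$$

**Lemma 5.** *For $\|v\|\le3\rho$ there is an injective map $p:Y(v)\to{\rm Fix}_n$ with the following properties. Each $p(z)$ is a saddle at which $Df^n$ has eigenvalues $|\lambda^s|<1/T$ and $|\lambda^u|>T$. Moreover $\|f^k(p(z))-z_k\|\le6N^2\rho$ for $0\le k\le n$.*

*Proof.* Let $z\in Y(v)$ and $\Gamma=Df^n(z)$. Then
$$|\det(\Gamma-I)|=|1-{\rm tr}\,\Gamma+\det\Gamma|\ge2.$$
Since $\|\Gamma\|\le N$, it follows that $\|(\Gamma-I)^{-1}\|\le(N+1)/2\le N$.

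On the closed ball of radius $N^{-5}$ about $z$, (7) gives $\|Df^n-\Gamma\|\le N^{-2}$. So the map $z'\mapsto z'-(\Gamma-I)^{-1}F(z')$ is $\frac12$-Lipschitz on this ball. It moves $z$ by at most $3N\rho$. Hence $F$ is injective on the ball and has a zero $p(z)$ with $\|p(z)-z\|\le6N\rho$. The estimate for the iterates follows from (7).

We have $|{\rm tr}\,Df^n(p(z))|\ge T+2$, and the determinant has modulus at most $1$. So one eigenvalue has modulus at least $T+1$, and the other has modulus at most $1/(T+1)$.

Finally, suppose that $z,z'\in Y(v)$ and $p(z)=p(z')$. Then $\|z-z'\|\le12N\rho\le N^{-5}$ and $F(z)=F(z')$, so $z=z'$. $\square$

*Proof of Theorem 2.* Take $A=8$. By (14) there is $v$ with $\|v\|\le3\rho$ and $b(v)\le n^CT^4d^{n/2}$. Lemma 5 then provides $d^n-b(v)$ distinct saddles of the required kind. The cases $2\le n<8$ are absorbed by increasing $C$. $\square$

*Proof of Corollaries 1 and 2.* A point of ${\rm Fix}_n\setminus{\rm Per}_n$ has period at most $n/2$. Therefore
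$$\#({\rm Fix}_n\setminus{\rm Per}_n)\le\sum_{k\le n/2}d^k\le2d^{n/2}.\tag{15}$$
Together with Theorem 2 for $T=1$, this gives the asymptotic formula in Corollary 1. For even $n$ we have $\#{\rm Per}_n\le d^n-\#{\rm Fix}_{n/2}$, and Theorem 2 gives $\#{\rm Fix}_{n/2}\ge d^{n/2}-n^Cd^{n/4}$.

Let $s_n$ be the number of saddles in ${\rm Fix}_n$. For small $t$,
$$(1-dt)\zeta_f(t)=\exp\sum_{n\ge1}\frac{s_n-d^n}{n}\,t^n.$$
By Theorem 2 the series converges for $|t|<d^{-1/2}$. $\square$

*Proof of Theorem 1.* Constants may now depend on $\Omega$ and $\theta$. We may assume that $n$ is large. Put $m=\lfloor n/2\rfloor$ and
$$h=d^{-n/2}H\circ f^{-m},\qquad h_0=d^{-n/2}M\circ f^{-m}=\max\big(d^{\,n/2-m}G^+,\ d^{\,m-n/2}G^-\big).$$
The function $h_0$ depends only on the parity of $n$. By Lemma 1, (9) and the invariance of $\mu$,
$$|h-h_0|\le Cn\,d^{-n/2},\qquad(dd^ch_0)^2=\mu,\qquad(dd^ch)^2=\tilde\mu_n:=d^{-n}(f^m)_*F^*\nu.\tag{16}$$

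*The upper bound.* Take $T=1$ and $A=7+1/\theta$, and let $\phi\in\mathcal P_\theta$. We first compare $\tilde\mu_n$ with $\mu$.

Fix $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $K$. By Lemma 1 and (5), $G\le Cd^{-m}$ on $f^m(X)$. So for large $n$ we have $\chi=1$ on $f^m(X)$, which contains the support of $\tilde\mu_n$.

Suppose for the moment that $\phi$ is smooth, and put $\Psi=(\phi+2)^2+\|z\|^2$. Then $dd^c\Psi$ dominates $dd^c\phi$, $d\phi\wedge d^c\phi$ and $dd^c\|z\|^2$. By the Cauchy–Schwarz inequality, $\pm dd^c(\chi\phi)\le C\,dd^c\Psi$. Hence
$$\begin{aligned}\Big|\int\phi\,d\tilde\mu_n-\int\phi\,d\mu\Big|&=\Big|\int(h-h_0)\,dd^c(\chi\phi)\wedge dd^c(h+h_0)\Big|\\&\le Cn\,d^{-n/2}\int_{{\rm supp}\,\chi}dd^c\Psi\wedge dd^c(h+h_0)\ \le\ Cn\,d^{-n/2}.\end{aligned}\tag{17}$$
The last step is the Chern–Levine–Nirenberg inequality, since $\Psi$, $h$ and $h_0$ are psh and uniformly bounded near ${\rm supp}\,\chi$. Convolution extends (17) to every $\phi\in\mathcal P_\theta$.

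We now compare $\tilde\mu_n$ with $P_n$. By definition,
$$\int\phi\,d\tilde\mu_n=d^{-n}\int\sum_{F(z)=v}\phi(z_m)\,d\nu(v).$$
Fix a regular value $v$ of $F$ with $\|v\|\le3\rho$. The set $S(v)=f^m(p(Y(v)))$ consists of $d^n-b(v)$ saddles in ${\rm Fix}_n$. By the choice of $A$ we have $(6N^2\rho)^\theta\le N^{-1}\le d^{-n}$. So Lemma 5 gives
$$\Big|\sum_{F(z)=v}\phi(z_m)-\sum_{q\in S(v)}\phi(q)\Big|\le b(v)+1.$$
The set $P_n\setminus S(v)$ has at most $b(v)$ points, even when counted with multiplicity. The set $S(v)\setminus P_n$ consists of saddles of period less than $n$, so by (15) it has at most $2d^{n/2}$ points. Thus
$$\Big|\sum_{F(z)=v}\phi(z_m)-\sum_{q\in P_n}\phi(q)\Big|\le2b(v)+1+2d^{n/2}.$$
Integrate with respect to $\nu$, divide by $d^n$, and use (14) and (17). This proves (2).

*The lower bound.* Take $A=8$. We use $h$ itself as the test function. It is psh, nonnegative, and zero on ${\rm Fix}_n$.

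Choose disjoint compact sets $K_1,K_2$ of positive $\mu$-measure, and let $r>0$ be the distance between them. On $K_1\cap f^{-n}K_2$ we have $\|F\|\ge r$, and hence $H\ge\log(r/\rho)-1\ge n$ for large $n$. By mixing, the measure of this set tends to $\mu(K_1)\mu(K_2)>0$. Therefore
$$\int h\,d\mu-d^{-n}\sum_{q\in P_n}h(q)=d^{-n/2}\int H\,d\mu\ge c\,n\,d^{-n/2}.\tag{18}$$

It remains to bound a Hölder norm of $h$ independently of $n$. Take a ball $\mathbf B(R')\supset\Omega$. Let $\theta_1\in(0,1]$ be a Hölder exponent for $G^\pm$ on $\mathbf B(R'+1)$, and put $\Phi=F\circ f^{-m}$ and $\varepsilon=d^{-n/(2\theta_1)}$.

By Lemma 1, $\log^+\|\Phi\|=d^{n/2}h_0+O(1)$. On the $\varepsilon$-ball about a point $z\in\mathbf B(R')$, the function $d^{n/2}h_0$ varies by $O(1)$. So $\|\Phi\|\le C\max(1,\|\Phi(z)\|)$ on this ball, and Cauchy's estimate gives
$$\|D\Phi(z)\|\le C\varepsilon^{-1}\max(1,\|\Phi(z)\|).$$
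The gradient of $h$ vanishes where $\|\Phi\|\le\rho$, and is at most $\|D\Phi\|/\|\Phi\|$ elsewhere. Hence on $\mathbf B(R')$ the function $h$ is Lipschitz with constant $C/(\varepsilon\rho)\le e^{C_3n}$, for some constant $C_3$.

Let $z,z'\in\mathbf B(R')$ and $s=\|z-z'\|$. If $s\le e^{-2C_3n}$, then $|h(z)-h(z')|\le s^{1/2}$. If $s>e^{-2C_3n}$, then (16) gives
$$|h(z)-h(z')|\le Cs^{\theta_1}+Cd^{-n/4}\le Cs^{\theta_0},\qquad\theta_0=\min\Big(\frac12,\ \theta_1,\ \frac{\log d}{8C_3}\Big).$$
Since $h$ is also uniformly bounded on $\Omega$, we conclude that $h/C\in\mathcal P_\theta$ for every $\theta\le\theta_0$, with $C$ independent of $n$. Now (3) follows from (18). $\square$

## References

[BCS] J. Buzzi, S. Crovisier and O. Sarig, Continuity properties of Lyapunov exponents for surface diffeomorphisms. Invent. Math. 230, 767–849 (2022)

[BLS1] E. Bedford, M. Lyubich and J. Smillie, Polynomial diffeomorphisms of $\mathbf C^2$. IV: The measure of maximal entropy and laminar currents. Invent. Math. 112, 77–125 (1993)

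[BLS2] E. Bedford, M. Lyubich and J. Smillie, Distribution of periodic points of polynomial diffeomorphisms of $\mathbf C^2$. Invent. Math. 114, 277–288 (1993)

[BS1] E. Bedford and J. Smillie, Polynomial diffeomorphisms of $\mathbf C^2$: Currents, equilibrium measure and hyperbolicity. Invent. Math. 103, 69–99 (1991)

[BS3] E. Bedford and J. Smillie, Polynomial diffeomorphisms of $\mathbf C^2$. III: Ergodicity, exponents and entropy of the equilibrium measure. Math. Ann. 294, 395–420 (1992)

[D] T.-C. Dinh, Decay of correlations for Hénon maps. Acta Math. 195, 253–264 (2005)

[DDK1] H. de Thélin, T.-C. Dinh and L. Kaufmann, Exponential equidistribution of periodic points of endomorphisms of $\mathbf P^k$. Preprint (2025)

[DDK2] H. de Thélin, T.-C. Dinh and L. Kaufmann, Quantitative dynamics of complex Hénon maps. arXiv:2609.36105

[DS] T.-C. Dinh and N. Sibony, Equidistribution of saddle periodic points for Hénon-type automorphisms of $\mathbf C^k$. Math. Ann. 366, 1207–1251 (2016)

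[Du] R. Dujardin, Laminar currents and birational dynamics. Duke Math. J. 131, 219–247 (2006)

[FM] S. Friedland and J. Milnor, Dynamical properties of plane polynomial automorphisms. Ergodic Theory Dyn. Syst. 9, 67–99 (1989)

[FRL] C. Favre and J. Rivera-Letelier, Équidistribution quantitative des points de petite hauteur sur la droite projective. Math. Ann. 335, 311–361 (2006)

[FS] J. E. Fornæss and N. Sibony, Complex Hénon mappings in $\mathbf C^2$ and Fatou–Bieberbach domains. Duke Math. J. 65, 345–380 (1992)

[GV] T. Gauthier and G. Vigny, Quantitative equidistribution of periodic points for rational maps. arXiv:2505.02608

[Kl] M. Klimek, Pluripotential Theory. Oxford University Press (1991)

[LT] G. Liao and Y. Tong, Periodic orbit asymptotics and dynamical zeta functions for smooth surface diffeomorphisms. arXiv:2611.30294

[LZ] M. Luo and Q. Zhou, Equidistribution of saddle periodic points for automorphisms on compact Kähler manifolds. arXiv:2609.30204

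[PR] E. Pujals and F. Rodriguez Hertz, Critical points for surface diffeomorphisms. J. Mod. Dyn. 1, 615–648 (2007)

[Si] N. Sibony, Dynamique des applications rationnelles de $\mathbf P^k$. Panoramas et Synthèses 8, 97–185 (1999)

[Y] Y. Yomdin, Volume growth and entropy. Israel J. Math. 57, 285–300 (1987)
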